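\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\SH}{\mathrm{SH}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{More than two closed orbits for non-degenerate Reeb flows}
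\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D40, 37J46, 37J55}
\keywords{Closed orbits, Reeb flows, symplectic homology, Smith inequality, mean index}

\begin{abstract}
Let $M^{2n+1}$ be the boundary of a Weinstein domain whose first Chern class and rational symplectic homology vanish. We prove that every non-degenerate Reeb flow on $M$ has at least $\min\{n+1,4\}$ simple closed orbits. Nothing is assumed about the indices or the mean indices of the orbits. In particular, the multiplicity conjecture holds for all non-degenerate star-shaped hypersurfaces in $\R^6$ and $\R^8$, and in all higher dimensions such hypersurfaces carry at least four closed characteristics. The main step shows that, if there are only finitely many simple closed orbits, then all mean indices are positive and the number of good orbits of index $j>n$ depends only on the parity of $j$.
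\end{abstract}

\maketitle

\section{Introduction}

Let $\xi$ be a co-oriented contact structure on a closed manifold $M^{2n+1}$. A contact form $\alpha$ for $\xi$ determines a Reeb vector field, which spans $\ker d\alpha$ and on which $\alpha$ equals one. The form and its flow are \emph{non-degenerate} if no closed orbit, simple or iterated, has a linearized return map with eigenvalue one. We write $\mu(\ga)$ for the Conley--Zehnder index of a closed orbit $\ga$ and $\Delta(\ga)$ for its mean index. A simple orbit $\ga$ is \emph{alternating} if $\mu(\ga)$ and $\mu(\ga^2)$ have different parities. The even iterates of alternating orbits are \emph{bad}, and all other closed orbits are \emph{good}.

In dimension three every Reeb flow has a closed orbit \cite{Tau}, and in fact two simple ones \cite{CH}. In higher dimensions, the most general result free of index assumptions is due to Abreu, Gutt, Kang and Macarini \cite[Theorem 1.1]{AGKM}. Let $W$ be a strong filling of $M$ with $c_1(TW)=0$, and let $\HC_*(W)$ be its positive equivariant symplectic homology. Their theorem gives two simple closed orbits for every non-degenerate contact form if, for some $K\in\N$,
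\begin{equation}\label{eq:AGKM}
\dim \HC_n(W)<\dim\HC_{n+jK}(W)\quad\text{for all } j\in\N .
\end{equation}
(It also has versions for negative degrees and for prescribed homotopy classes.) The basic example is the standard sphere $S^{2n+1}$, for which two orbits were found earlier in \cite{HL,Gur,Ka}.

The multiplicity conjecture predicts $n+1$ simple closed orbits on $S^{2n+1}$. This is known for dynamically convex forms: see \cite{LZ,GK} for the non-degenerate case and \cite{CGG1} in general. For non-degenerate forms, dynamical convexity can be weakened. It suffices to exclude a few small values of the index together with some values of the mean index \cite{DLLW,GGM}, or to assume that all mean indices have absolute value at least one \cite{FZ}. On $S^5$ it suffices that no simple orbit has index zero \cite{DLLQW}. Further results under index conditions are in \cite{AM,Liu,Xie}. Without such conditions the bound has remained two: the existence of a third orbit for non-degenerate flows on the sphere is listed as open in \cite[Section 1.1]{CGG3}.

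We go beyond two orbits for the fillings whose symplectic homology vanishes. These fillings satisfy \eqref{eq:AGKM} with $K=2$, by \eqref{eq:h} below. Throughout, Liouville domains are connected, and indices are computed using a fixed trivialization of $\Lambda^{n+1}_\C TW$. Put
\[
b_k=\dim H^k(W;\Q),\qquad r_W=\sum_{k\geq 0}(n+1-k)\,b_k .
\]

\begin{theorem}\label{thm:main}
Let $(M^{2n+1},\xi)$ be the boundary of a Liouville domain $W$ with $c_1(TW)=0$ and $\SH_*(W;\Q)=0$. Then every non-degenerate Reeb flow on $(M,\xi)$ has either at least $r_W$ simple closed orbits, or at least two simple closed orbits of even index and two of odd index. In particular, it has at least $\min\{r_W,4\}$ simple closed orbits.
\end{theorem}

\begin{remark}\label{rmk:weinstein}
If $b_k=0$ for $k>n+1$, as is the case for Weinstein domains, then $r_W\geq n+1$. The theorem then gives three orbits in dimension five and four orbits in every dimension greater than five.
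\end{remark}

Theorem \ref{thm:main} rests on a description of the flows with finitely many simple closed orbits. Let $c_j$ be the number of good closed orbits of index $j$. For $j\in\Z$ let $\ep(j)$ be the sign $(-1)^{j-n}$. Denote by $\SH^t_*(W;\F_p)$ the symplectic homology below action $t$ with coefficients in the field with $p$ elements.

\begin{theorem}\label{thm:structure}
Let $W$ be as in Theorem \ref{thm:main}, and suppose that a non-degenerate Reeb flow on $(M,\xi)$ has only finitely many simple closed orbits. Then:
\begin{itemize}
\item[(a)] every closed orbit has positive mean index;
\item[(b)] there are integers $D_+$ and $D_-$ such that $c_j=D_{\ep(j)}$ for all $j\geq n+1$;
\item[(c)] $\max_t\dim\SH^t_*(W;\F_p)=D_++D_-$ for every sufficiently large prime $p$.
\end{itemize}
\end{theorem}

\begin{remark}
For star-shaped domains, negative mean indices were ruled out by \c{C}ineli, Ginzburg and G\"urel \cite[Theorem B]{CGG2}. The absence of orbits with zero mean index is a conjecture which, for non-degenerate hypersurfaces, had been proved up to $\R^6$; see the introduction of \cite{LLX}. Item (a) proves it for non-degenerate hypersurfaces in all dimensions. It also shows that the hypotheses of non-zero or positive mean index can be dropped from the multiplicity results for the sphere in \cite{DLLW,GGM,FZ}.
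\end{remark}

\begin{remark}
Let $w(\ga)=1/2$ if the simple orbit $\ga$ is alternating and $w(\ga)=1$ otherwise. Taking densities in (b) gives
\[
\sum_{\ga\text{ simple},\ \ep(\mu(\ga))=\pm}\frac{2w(\ga)}{\Delta(\ga)}=D_\pm\in\Z .
\]
Viterbo's resonance identity \cite{Vit} computes the difference of these two sums. Here each of them is an integer.
\end{remark}

\subsubsection*{\bf Star-shaped hypersurfaces}\hfill\\[-2ex]

The ball has vanishing symplectic homology and $r_W=n+1$. Hence we have the following result.

\begin{corollary}\label{cor:sphere}
Every non-degenerate Reeb flow on the standard contact sphere $S^{2n+1}$ has at least $\min\{n+1,4\}$ simple closed orbits.
\end{corollary}

Irrational ellipsoids show that this is sharp for $S^5$ and $S^7$. For $n\geq4$ we do not reach the conjectured bound $n+1$, and Remark \ref{rmk:limit} shows that our counting relations alone cannot give a fifth orbit. By Lemma \ref{lemma:q=0}, the non-degenerate conjecture would follow in all dimensions from a positive answer to the next question.

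\vskip .2cm
\noindent{\bf Question:} In Theorem \ref{thm:structure}, is $D_++D_-$ always equal to $\sum_k b_k$?
\vskip .2cm

\subsubsection*{\bf Subcritical, flexible and displaceable fillings}\hfill\\[-2ex]

Symplectic homology vanishes for subcritical Weinstein domains \cite{Cie}, for flexible ones \cite{BEE,MS}, and for Liouville domains whose boundary is displaceable in a convex exact symplectic manifold \cite[Theorem 13.4]{Rit}. So Theorem \ref{thm:main} and Remark \ref{rmk:weinstein} give the following.

\begin{corollary}
Let $W^{2n+2}$ be a Weinstein domain with $c_1(TW)=0$ which is subcritical, flexible or displaceable in the above sense. Then every non-degenerate Reeb flow on $\partial W$ has at least $\min\{n+1,4\}$ simple closed orbits.
\end{corollary}

\subsubsection*{\bf Arbitrary fillings}\hfill\\[-2ex]

We do not obtain a third orbit when the symplectic homology is non-zero. However, one of our lemmas weakens the hypothesis \eqref{eq:AGKM} for all fillings whose equivariant homology is eventually periodic.

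\begin{theorem}\label{thm:general}
Let $W$ be a strong filling of $(M,\xi)$ with $c_1(TW)=0$. Suppose that, for large $j$, the sequence $\dim\HC_j(W)$ is finite, periodic and not identically zero. Then every non-degenerate Reeb flow on $(M,\xi)$ has at least two simple closed orbits, except possibly in the following case: for some $\Delta\in\N$, the homology $\HC_*(W)$ has dimension one in the degrees $k\Delta$, where $k$ runs over all positive integers or over the odd ones, and vanishes in all other degrees.
\end{theorem}

The exceptional homologies do not satisfy \eqref{eq:AGKM}.

\vskip .2cm
\noindent{\bf Method.} When symplectic homology vanishes and there are finitely many simple orbits, $\dim\SH^t(W;\F_p)$ is bounded in $t$. By the Smith inequality \cite{Sei15,SZ} it then takes its maximal value on arbitrarily long intervals. This idea is due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG1,CGG2}, following Shelukhin \cite{She}. In \cite{CGG1}, dynamical convexity is used to show that the maximum is one. We do not compute the maximum. Instead we show that the BV operator vanishes on those intervals. This determines the effect of each orbit on the graded homology and leads to Theorem \ref{thm:structure}. The second new ingredient is Lemma \ref{lemma:rigid}: a single orbit whose index counts are periodic has linear index growth. The remaining counting uses index recurrence as in \cite{LZ,DLLW,GGM,AGKM}, and is close to the one in \cite{FZ}.

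\vskip .2cm
\noindent{\bf Organization of the paper.} Section \ref{sec:SH} collects the Floer-theoretic input, including a refinement of the Smith inequality. Section \ref{sec:index} contains two lemmas on indices of iterates. Theorems \ref{thm:structure}, \ref{thm:main} and \ref{thm:general} are proved in Sections \ref{sec:structure}, \ref{sec:main} and \ref{sec:general} respectively.

\section{Filtered symplectic homology and the Smith inequality}\label{sec:SH}

Let $W^{2n+2}$ be a Liouville domain with $c_1(TW)=0$ and let $\alpha$ be a non-degenerate contact form on $(M,\xi)=\partial W$. After moving the boundary inside the completion, we may assume that $\alpha$ is the restriction of the Liouville form. Let $T(\ga)$ be the period of a closed orbit $\ga$, let $\cS$ be the set of all periods and put $T_{\min}=\min\cS$. The set $\cS$ is closed and discrete, and $k\cS\subset\cS$ for all $k\in\N$.

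\subsection{Standard properties}
For $t>0$ not in $\cS$, let $V^t_*=\SH^t_*(W)$ be the Floer homology of an admissible Hamiltonian of slope $t$, taking all free homotopy classes. Unless stated otherwise the coefficient field is $\F_p$, with $p$ an odd prime. We use the following facts.

\begin{itemize}
\item[(V1)] The spaces $V^t$ are finite dimensional. The continuation map $V^a\to V^b$ is an isomorphism if $[a,b]\cap\cS=\emptyset$, and $\SH_*(W)=\varinjlim V^t_*$. For $t<T_{\min}$ we have $V^t_j\cong H^{n+1-j}(W)$.

\item[(V2)] For $a<b$ there is an exact sequence
\[
\cdots\to V^a_j\to V^b_j\xrightarrow{\ \pi\ }V^{(a,b)}_j\xrightarrow{\ \delta\ }V^a_{j-1}\to\cdots .
\]
If $(a,b)$ contains exactly one point of $\cS$, then $V^{(a,b)}$ has a basis consisting of two elements $\check\ga$ and $\hat\ga$, of degrees $\mu(\ga)$ and $\mu(\ga)+1$, for each good orbit $\ga$ with that period. In general, $\dim V^{(a,b)}_j$ is at most the number of good orbits with period in $(a,b)$ and index $j$ or $j-1$. See \cite{CFHW,BO09}.

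\item[(V3)] The BV operator $B$ has degree one and square zero. It acts on $V^t$ and $V^{(a,b)}$ and commutes up to sign with the maps in (V2). On the basis above, $B\check\ga=\pm k\hat\ga$ and $B\hat\ga=0$, where $k$ is the covering multiplicity of $\ga$. See \cite[Sections 2 and 3]{BO17}.

\item[(V4)] There are products $V^s\otimes V^t\to V^{t'}$ for $t'>s+t$, compatible with continuation. For small $s$, multiplication by $1\in H^0(W)\subset V^s$ is the continuation map. See \cite{Rit}.

\item[(V5)] The rational homology $\HC_*(W)$ is the homology of a complex generated by the good orbits and graded by $\mu$ \cite[Proposition 3.3]{GG}. This also holds, over the Novikov field, for strong fillings with $c_1(TW)=0$ \cite[Section 2]{AGKM}.
\end{itemize}

If $\SH_*(W;\Q)=0$, then the equivariant symplectic homology vanishes too \cite[Theorem 1.2]{BO17}, and $\HC_j(W)\cong\bigoplus_{l\geq0}H_{j+n-2l}(W,\partial W;\Q)$; see \cite[Section 5]{AGKM}. By Poincar\'e duality,
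\begin{equation}\label{eq:h}
h_j:=\dim\HC_j(W)=\sum_{l\geq0}b_{n+2-j+2l}.
\end{equation}

The next lemma is well known; cf. \cite{GS,CGG1}. We include the argument because the constant must not depend on $p$.

\begin{lemma}\label{lemma:vanishing}
If $\SH_*(W;\Q)=0$, there are constants $C$ and $p_0\geq3$ such that, for every prime $p\geq p_0$, the map $V^t\to V^{t'}$ vanishes whenever $t'>t+C$.
\end{lemma}

\begin{proof}
The unit is an integral class, and its image in $\SH^C(W;\Q)$ is zero for some $C\notin\cS$. So its image in $\SH^C(W;\Z)$ is killed by some $N\in\N$, and its image in $V^C$ is zero for $p>N$. By (V4), the map $V^t\to V^{t'}$ is multiplication by this image.
\end{proof}

\subsection{The Smith inequality and the BV operator}
The Smith inequality used in \cite{CGG1,CGG2} says that $\dim V^t\leq\dim V^{pt}$. We need a refinement which records that the $\Z_p$-symmetry extends to a circle action. Its counterpart for spaces with a circle action is classical.

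\begin{proposition}\label{prop:smith}
Let $p$ be an odd prime and $pt\notin\cS$. Then
\[
\dim V^t\leq\dim V^{pt}-2\rk\big(B\colon V^{pt}\to V^{pt}\big).
\]
\end{proposition}

\begin{proof}
Take an admissible autonomous Hamiltonian $H$ of slope $t$ such that $K=pH$ is also admissible. Then $V^t=\HF(H)$ and $V^{pt}=\HF(K)$.

Let $G$ be $S^1$ or its subgroup $\Z_p$. We recall the Borel construction of $\HF^G_*(K)$. Choose a $G$-invariant metric on $S^{2N+1}$ and a $G$-invariant function which descends to a Morse function on $S^{2N+1}/G$. Choose also a generic family $(K_z,J_z)$, $z\in S^{2N+1}$, of time-dependent compactly supported perturbations of $K$ and of admissible almost complex structures. The family must be invariant under the simultaneous action of $G$ on $z$ and on time. The generators are the $G$-orbits of pairs $(z,x)$, where $z$ is a critical point and $x$ is a $1$-periodic orbit of $K_z$. The differential counts $G$-orbits of pairs consisting of a gradient line $z(s)$ and a solution of the Floer equation for $(K_{z(s)},J_{z(s)})$. By continuation the homology does not depend on these choices, and in each degree it is independent of $N$ for large $N$. For $G=S^1$ this is the construction of \cite{BO17}. For $G=\Z_p$ we may take every $K_z$ to be the $p$-th iterate of one perturbation of $H$, which gives the homological version of the construction of \cite{SZ}.

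\smallskip
\noindent\emph{Step 1: localization.} For an exact symplectic automorphism $\phi$ of a Liouville domain, Shelukhin and Zhao \cite[Theorem A and its corollary]{SZ} construct an isomorphism of $\F_p((u))$-vector spaces
\[
\HF^*(\phi)\otimes\F_p((u))\langle\theta\rangle\cong\widehat{\HF}{}^*_{\Z_p}(\phi^p).
\]
Here $\langle\theta\rangle$ is an exterior algebra on one generator. The right hand side is obtained from the $\Z_p$-equivariant Floer cohomology of $\phi^p$ by inverting the degree two variable $u$ and completing. As in \cite{CGG1}, we apply this to the time-one map of a generic perturbation of $H$. The equivariant cohomology is thus a finitely generated graded $\F_p[u]$-module of rank $2\dim V^t$. Dualizing, we get
\begin{equation}\label{eq:loc}
\dim\HF^{\Z_p}_j(K)+\dim\HF^{\Z_p}_{j+1}(K)=2\dim V^t\quad\text{for large }j .
\end{equation}

\noindent\emph{Step 2: comparison of the two groups.} We claim that
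\begin{equation}\label{eq:gysin}
\dim\HF^{\Z_p}_j(K)\leq\dim\HF^{S^1}_j(K)+\dim\HF^{S^1}_{j-1}(K).
\end{equation}
This comes from the Gysin sequence of the circle bundle $S^{2N+1}/\Z_p\to\C P^N$. The argument is the one given in \cite[Section 5]{BO13} for $S^{2N+1}\to\C P^N$, with all spaces divided by $\Z_p$.

Fix regular $S^1$-invariant data, with chain complex $C_*$, and regard them as Morse--Bott data for $\Z_p$. A generator $P$ of $C_*$ is a free $S^1$-orbit of pairs $(z,x)$, so $P/\Z_p$ is a circle. The orientation local system on this circle is trivial, because it is equivariant under the free transitive action of $S^1/\Z_p$. Choose a generic perfect Morse function on each of these circles. Then $\HF^{\Z_p}_*(K)$ is computed by the cascade complex $C'_*$. It has two generators $m_P$ and $M_P$ for each $P$, of degrees $|P|$ and $|P|+1$.

By regularity, $|P|-|P'|\geq1$ whenever there is a non-constant trajectory from $P$ to $P'$. So the only possible contributions from $M_P$ to a generator $m_{P'}$ are the two Morse lines in $P/\Z_p$, and these cancel. Hence the $M_P$ span a subcomplex. A contribution from $M_P$ to $M_{P'}$, or from $m_P$ to $m_{P'}$, has $|P|-|P'|=1$, and so contains exactly one Floer trajectory. The trajectories from $P$ to $P'$ then form finitely many free $S^1$-orbits, which are the ones counted by the differential of $C_*$. Modulo $\Z_p$, each such orbit is mapped diffeomorphically onto $P/\Z_p$ and onto $P'/\Z_p$ by the asymptotic evaluation maps. It therefore gives exactly one cascade of each of the two kinds, with the sign it has in $C_*$, up to an overall convention. We obtain an exact sequence of complexes
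\[
0\to C_{*-1}\to C'_*\to C_*\to0,
\]
and \eqref{eq:gysin} follows.

\smallskip
\noindent\emph{Step 3: the $S^1$-equivariant group.} There is a spectral sequence converging to $\HF^{S^1}_*(K)$ with $E^2_{2l,i}=V^{pt}_i$ for $l\geq0$, with zero odd columns, and with $d^2=B$; see \cite[Section 2]{BO17}. Thus $E^3_{2l,i}=H_i(V^{pt},B)$ for $l\geq1$. Since $V^{pt}$ is finite dimensional, the column $l=0$ does not contribute in large total degree. So for large $j$ the right hand side of \eqref{eq:gysin} is at most
\[
\dim H_*(V^{pt},B)=\dim V^{pt}-2\rk B .
\]
Together with \eqref{eq:loc} this proves the proposition.
\end{proof}

Where $B$ vanishes, the orbits determine how the Poincar\'e polynomial $P_t(z)=\sum_j\dim V^t_j\,z^j$ changes.

\begin{lemma}\label{lemma:telescope}
Let $0<a<b$ be outside $\cS$. Suppose that $B=0$ on $V^t$ for all $t\in[a,b]\setminus\cS$, and that no orbit with period in $(a,b)$ has multiplicity divisible by $p$. Then
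\begin{equation}\label{eq:telescope}
P_b(z)-P_a(z)=(z-z^{-1})\sum_{\ga\text{ good},\ a<T(\ga)<b}z^{\mu(\ga)} .
\end{equation}
\end{lemma}

\begin{proof}
By additivity we may assume that $(a,b)$ contains exactly one period. By (V3) and the hypothesis on multiplicities, the kernel and the image of $B$ on $V^{(a,b)}$ both equal the span of the $\hat\ga$. Since $B$ vanishes on $V^a$ and $V^b$, we have $\delta B=0$ and $B\pi=0$. Hence
\[
\im B\subset\ker\delta=\im\pi\subset\ker B,
\]
and all these spaces coincide. So the cokernel of $V^a\to V^b$ has one generator of degree $\mu(\ga)+1$ for each good orbit $\ga$. Its kernel has as a basis the elements $\delta\check\ga$, of degree $\mu(\ga)-1$.
\end{proof}

\section{Indices of iterated orbits}\label{sec:index}

Let $\ga$ be a simple closed orbit of a non-degenerate form. Define $s(x)=1-2\{x\}$ for non-zero $x\in\R/\Z$, where $\{x\}$ is the fractional part. By the iteration formula \cite{Lon}, there are irrational numbers $\theta_1,\dots,\theta_e\in(0,1)$, with $0\leq e\leq n$, such that
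\begin{equation}\label{eq:iteration}
\mu(\ga^k)=k\Delta(\ga)+\sum_{l=1}^e s(k\theta_l)\quad\text{for all }k\in\N .
\end{equation}
In particular, $|\mu(\ga^k)-k\Delta(\ga)|\leq n$. All good iterates of $\ga$ have index of the same parity as $\mu(\ga)$. Let $c_j(\ga)$ be the number of good iterates of $\ga$ with index $j$. If $\Delta(\ga)>0$, this number is finite and vanishes for $j<-n$.

The first lemma is a form of the common index jump, or index recurrence, theorem \cite{LZ,GG,GGM}. We prove it since we need the gaps between recurrences to be bounded.

\begin{lemma}\label{lemma:recurrence}
Let $\ga_1,\dots,\ga_r$ be simple orbits with positive mean indices, and let $N\geq n$. Every sufficiently long interval in $(0,\infty)$ contains an even integer $d$ such that
\[
c_{d+m}(\ga_i)=c_m(\ga_i)+c_{-m}(\ga_i)+e_{i,m}\quad\text{for all $i$ and all }|m|\leq N,
\]
where the $e_{i,m}$ are as follows. If $\ga_i$ is alternating, they all vanish. Otherwise $e_{i,m}=1$ for exactly one $m$, which satisfies $|m|\leq n$ and $m\equiv\mu(\ga_i)\pmod 2$, and $e_{i,m}=0$ for the other $m$.
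\end{lemma}

\begin{proof}
Write $\Delta_i=\Delta(\ga_i)$ and let $\theta_{il}$ be the numbers in \eqref{eq:iteration} for $\ga_i$. Let $\mu_i(k)$ be the right hand side of \eqref{eq:iteration}, for any non-zero $k\in\Z$, so that $\mu_i(-k)=-\mu_i(k)$. Fix $\ell_0$ with $\ell_0\Delta_i>N+n+1$ for all $i$.

Given $\eta>0$, consider the even integers $d>0$ for which all the numbers $d/(2\Delta_i)$ and $d\theta_{il}/\Delta_i$ are within $\eta$ of integers. They correspond to the return times of a rotation of a torus to a neighborhood of the origin, so they have bounded gaps. Let $k_i$ be the even integer closest to $d/\Delta_i$. After discarding finitely many $d$ we have $k_i>\ell_0$. Moreover $|k_i\Delta_i-d|<2\eta\Delta_i$, and each $k_i\theta_{il}$ is within $3\eta$ of an integer.

The function $s$ is continuous at $\ell\theta_{il}$ for $\ell\neq0$. So, if $\eta$ is small, the integer $\mu_i(k_i+\ell)-d-\mu_i(\ell)$ has absolute value less than one for $0<|\ell|\leq\ell_0$, and hence vanishes. For small $\eta$ we also have $|\mu_i(k_i)-d|\leq n$. For $|\ell|>\ell_0$, both $|\mu_i(\ell)|$ and $|\mu_i(k_i+\ell)-d|$ exceed $N$. Since $k_i$ is even, $\ga_i^{k_i+\ell}$ is good exactly when $\ga_i^{|\ell|}$ is. Thus the iterates with $\ell>0$ contribute $c_m(\ga_i)$ to $c_{d+m}(\ga_i)$, and those with $\ell<0$ contribute $c_{-m}(\ga_i)$. The term $e_{i,m}$ is the contribution of $\ga_i^{k_i}$, which is good exactly when $\ga_i$ is not alternating.
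\end{proof}

The second lemma says that the irregularities in the index sequence of one orbit cannot compensate each other. Related questions on Beatty-type sequences are studied in \cite{CGG3} in the dynamically convex setting.

\begin{lemma}\label{lemma:rigid}
Let $\ga$ be a simple orbit with $\Delta=\Delta(\ga)>0$. Suppose that $c_{j+K}(\ga)=c_j(\ga)$ for some $K\in\N$ and all large $j$. Then $\mu(\ga^k)=k\Delta$ for every good iterate $\ga^k$. In particular, $c_j(\ga)\leq1$ for all $j$.
\end{lemma}

\begin{proof}
We may assume that $e\geq1$ in \eqref{eq:iteration}. The average of $c_j(\ga)$ over $j>0$ is $1/\Delta$ or $1/(2\Delta)$, so $\Delta$ is rational. Put $\theta=(\theta_1,\dots,\theta_e)\in(\R/\Z)^e$. Choose an even $N\in\N$ such that $N\Delta\in K\Z$ and the closure $\T$ of $\Z N\theta$ is connected. Then $\T$ is a torus, and the points $mN\theta$ with $m\geq m_0$ are dense in it for every $m_0$. Each coordinate $x_l$ is a non-trivial character of $\T$, because $\theta_l$ is irrational.

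For $k\in\Z$ define
\[
Z_k=\{x\in\T\mid x_l+k\theta_l=0\text{ for some }l\},\qquad
\nu_k(x)=k\Delta+\sum_{l=1}^e s(x_l+k\theta_l)\quad\text{for }x\notin Z_k .
\]
The set $Z_k$ is a finite union of translated subtori of codimension one, which we call its \emph{walls}. For large $m$ we have
\begin{equation}\label{eq:nu}
\nu_k(mN\theta)=\mu(\ga^{mN+k})-mN\Delta\in\Z .
\end{equation}
By density and continuity, $\nu_k$ is integer valued, hence locally constant, on $\T\setminus Z_k$.

Let $\mathcal G$ be the set of odd integers if $\ga$ is alternating, and $\mathcal G=\Z$ otherwise. Call $x\in\T$ \emph{generic} if it lies in no $Z_k$. Generic points are dense. We claim that for every $j\in\Z$ the number
\begin{equation}\label{eq:count}
\#\{k\in\mathcal G\mid\nu_k(x)=j\}
\end{equation}
is the same for all generic $x$. Indeed, only the finitely many $k$ with $|k\Delta-j|\leq e$ can occur. Approximating $x$ by $mN\theta$ with $m$ large and using \eqref{eq:nu}, we see that \eqref{eq:count} equals $c_{j+mN\Delta}(\ga)$. This does not depend on the large integer $m$.

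Next, $Z_k$ and $Z_{k'}$ have no common wall if $k\neq k'$. Otherwise the equations $x_l=-k\theta_l$ and $x_{l'}=-k'\theta_{l'}$ both hold on some wall. The characters $x_l$ and $x_{l'}$ then have proportional differentials, so $ax_l=bx_{l'}$ on $\T$ for some non-zero integers $a$ and $b$. Evaluating at $N\theta$ gives $a\theta_l-b\theta_{l'}\in\Q$. Evaluating on the wall gives $ak\theta_l-bk'\theta_{l'}\in\Z$. Hence $a(k-k')\theta_l\in\Q$, a contradiction.

Now fix $k\in\mathcal G$, and consider two components of $\T\setminus Z_k$ which are adjacent along an open piece of a wall. Let $j$ be the value of $\nu_k$ on the first one. By the previous paragraph, this piece contains a point $y$ which lies in no $Z_{k'}$ with $k'\neq k$ and $|k'\Delta-j|\leq e$. For these $k'$ the function $\nu_{k'}$ is constant near $y$. Comparing \eqref{eq:count} at generic points close to $y$ on the two sides, we find that $\nu_k=j$ on the second component too. Since $\T$ is connected, $\nu_k$ is constant on $\T\setminus Z_k$.

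Each $x_l$ pushes the Haar measure of $\T$ forward to the Lebesgue measure, and $s$ has mean zero. So the constant is $k\Delta$. Finally, for $k\geq1$ we have $0\notin Z_k$ and $\nu_k(0)=\mu(\ga^k)$.
\end{proof}

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

Let $\ga_1,\dots,\ga_r$ be the simple closed orbits. We have $r\geq1$, since otherwise $\SH_*(W;\Q)$ would be non-zero by (V1). Define the \emph{ratio} of a closed orbit by $\rho(\ga)=\Delta(\ga)/T(\ga)$. It does not change under iteration, so the set $\mathcal R$ of ratios is finite. By \eqref{eq:iteration},
\begin{equation}\label{eq:ratio}
|\mu(\ga)-\rho(\ga)T(\ga)|\leq n .
\end{equation}
Let $C$ and $p_0$ be given by Lemma \ref{lemma:vanishing}, and put
\[
A=2r\Big(\frac{C+1}{T_{\min}}+1\Big),\qquad E=n+1+(C+1)\max_{\rho\in\mathcal R}|\rho| .
\]
These constants do not depend on $p$. The first lemma and the choice of intervals in the second follow \cite{CGG1,CGG2}.

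\begin{lemma}\label{lemma:bounded}
Let $p\geq p_0$ be prime. Then $D(p):=\max_t\dim V^t$ is at most $A$. Moreover, if $t>C+1$ and $V^t_j\neq0$, then $|j-\rho t|\leq E$ for some $\rho\in\mathcal R$.
\end{lemma}

\begin{proof}
For $t>C+1$ choose $a\in(t-C-1,t-C)$ outside $\cS$. The map $V^a\to V^t$ is zero, so $V^t$ injects into $V^{(a,t)}$. Both bounds then follow from (V2) and \eqref{eq:ratio}. For any other $t$, take $l$ with $p^lt>C+1$ and move $t$ slightly so that $p^lt\notin\cS$. Proposition \ref{prop:smith} gives $\dim V^t\leq\dim V^{p^lt}\leq A$.
\end{proof}

\begin{lemma}\label{lemma:window}
Let $L>0$ and let $p\geq p_0$ be a prime with $p>(r+1)L/T_{\min}$. There are arbitrarily large $a$ such that the interval $[a,b]$, with $b=a+L$, satisfies the hypotheses of Lemma \ref{lemma:telescope} and $\dim V^a=D(p)$.
\end{lemma}

\begin{proof}
Let $J_0$ be an open interval disjoint from $\cS$ on which $\dim V^t=D(p)$. By Proposition \ref{prop:smith} and maximality, $\dim V^t=D(p)$ for all $t\in p^lJ_0\setminus\cS$ and all $l\geq0$. Take $l$ large. An open interval of length $T_{\min}$ contains at most $r$ periods. So $p^lJ_0$ contains an open interval $J$ of length $T_{\min}/(r+1)$ which is disjoint from $\cS$.

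The interval $pJ$ is longer than $L$. For $t\in pJ\setminus\cS$ we have
\[
D(p)=\dim V^{t/p}\leq\dim V^t-2\rk B\leq D(p)-2\rk B,
\]
so $B=0$ on $V^t$ and $\dim V^t=D(p)$. If an orbit $\ga^{pk}$ had period in $pJ$, then $\ga^k$ would have period in $J$, which is impossible. So any $[a,a+L]\subset pJ$ with endpoints outside $\cS$ will do.
\end{proof}

Given $L$, choose first $p$ and then $[a,b]$ as in Lemma \ref{lemma:window}. Take $a>C+1$ so large that the sets of degrees
\[
\Omega_\rho=\{j\in\Z\mid |j-\rho t|\leq E\text{ for some }t\in[a,b]\},\qquad\rho\in\mathcal R,
\]
are pairwise disjoint. For $t\in\{a,b\}$ let $P^\rho_t$ be the part of $P_t$ with degrees in $\Omega_\rho$. By Lemma \ref{lemma:bounded}, $P_t=\sum_\rho P^\rho_t$, and all degrees in $P^\rho_t$ are within $E$ of $\rho t$.

Let $N^\rho_j$ be the number of good orbits with ratio $\rho$, index $j$ and period in $(a,b)$. By \eqref{eq:ratio}, if $N^\rho_j\neq0$ then $j\pm1\in\Omega_\rho$. So \eqref{eq:telescope} splits into one identity for each ratio:
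\begin{equation}\label{eq:split}
P^\rho_b(z)-P^\rho_a(z)=(z-z^{-1})\sum_jN^\rho_jz^j .
\end{equation}

\subsubsection*{\bf Proof of (a)}
Suppose that $\rho=\rho(\ga_i)\leq0$. Setting $z=1$ in \eqref{eq:split} gives $P^\rho_a(1)=P^\rho_b(1)\leq A$. Differentiating at $z=1$ gives
\[
2\sum_jN^\rho_j=(P^\rho_b)'(1)-(P^\rho_a)'(1)\leq P^\rho_a(1)\,(\rho L+2E)\leq2AE .
\]
The odd iterates of $\ga_i$ are good, so the left hand side is at least $L/T(\ga_i)-2$. Since $A$ and $E$ do not depend on $L$ or $p$, this is a contradiction for large $L$.

\subsubsection*{\bf Proof of (b)}
Now all ratios are positive. Let $c^\rho_j$ be the number of good orbits with ratio $\rho$ and index $j$, so that $c_j=\sum_\rho c^\rho_j$. Write $P[m]$ for the coefficient of $z^m$ in $P$. Summing the coefficients in \eqref{eq:split} gives
\begin{equation}\label{eq:coefficients}
N^\rho_j=\sum_{l\geq0}\big(P^\rho_a[j-1-2l]-P^\rho_b[j-1-2l]\big).
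\end{equation}
Let $j$ lie in the interval $I_\rho=(\rho a+E+1,\ \rho b-E)$, whose length is $\rho L-2E-1$. Then $j-1$ is above all degrees in $P^\rho_a$ and below all degrees in $P^\rho_b$. By \eqref{eq:ratio}, every orbit with ratio $\rho$ and index $j$ has period in $(a,b)$. Therefore
\begin{equation}\label{eq:constant}
c^\rho_j=N^\rho_j=\sum_{m\not\equiv j\ (\mathrm{mod}\ 2)}P^\rho_a[m]\qquad\text{for }j\in I_\rho .
\end{equation}
In particular, on $I_\rho$ the number $c^\rho_j$ depends only on the parity of $j$.

Fix $m\geq n+1$ and apply Lemma \ref{lemma:recurrence} with $N=m+2$. No orbit has index less than $-n$, and the correction terms vanish in degrees greater than $n$. So every sufficiently long interval contains an even $d$ with
\[
c^\rho_{d+m}=c^\rho_m\qquad\text{and}\qquad c^\rho_{d+m+2}=c^\rho_{m+2}.
\]
The required length does not depend on $L$. If $L$ is large enough, we can therefore arrange that $d+m$ and $d+m+2$ both lie in $I_\rho$. By \eqref{eq:constant}, $c^\rho_m=c^\rho_{m+2}$. This holds for all $m\geq n+1$, and summing over $\rho$ proves (b).

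\subsubsection*{\bf Proof of (c)}
Fix $L$ so that each $I_\rho$ has length greater than two, and let $p$ be any prime allowed by Lemma \ref{lemma:window}. Each $I_\rho$ contains two consecutive integers, both greater than $n$. By \eqref{eq:constant} and the periodicity of $c^\rho_j$, we have $P^\rho_a(1)=c^\rho_{n+1}+c^\rho_{n+2}$. Summing over $\rho$ gives $D(p)=P_a(1)=D_++D_-$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We may assume that the number $r$ of simple closed orbits is finite, so that Theorem \ref{thm:structure} applies. Say that a simple orbit $\ga$ has \emph{type} $\ep(\mu(\ga))$. Let $r_\pm$ be the number of non-alternating simple orbits of type $\pm$. Put
\[
b_+=\sum_{k\text{ even}}b_k,\quad b_-=\sum_{k\text{ odd}}b_k,\quad
R_+=\sum_{k\text{ even}}(n+1-k)b_k,\quad R_-=\sum_{k\text{ odd}}(n+1-k)b_k .
\]
Then $r_W=R_++R_-$ and $b_+\geq1$. By \eqref{eq:h}, $h_j=b_{\ep(j)}$ for large $j$.

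Let $U_j\geq0$ be the rank of the differential from degree $j+1$ to degree $j$ in the complex of (V5). Then
\begin{equation}\label{eq:morse}
c_j=h_j+U_j+U_{j-1}.
\end{equation}
For large $j$ this reads $U_j+U_{j-1}=D_{\ep(j)}-b_{\ep(j)}$. If the right hand side took two different values, the sequence $U_j$ would be unbounded, contradicting $0\leq U_j\leq c_j$. Hence
\begin{equation}\label{eq:q}
q:=D_+-b_+=D_--b_-\geq0,\qquad\text{and}\qquad U_j\leq q\ \text{ for large }j .
\end{equation}

Fix a large $N\equiv n\pmod2$. Apply Lemma \ref{lemma:recurrence} to all simple orbits, with $d>N+n$. By Theorem \ref{thm:structure}(b), $c_{d+m}=D_{\ep(m)}$ for $|m|\leq N$. Summing over $m$ of a given parity, we get
\begin{equation}\label{eq:r}
r_\pm=\sum_{|m|\leq N,\ \ep(m)=\pm}\big(D_\pm-c_m-c_{-m}\big).
\end{equation}
There is a similar formula for the homology:
\begin{equation}\label{eq:R}
R_\pm=\sum_{|m|\leq N,\ \ep(m)=\pm}\big(b_\pm-h_m-h_{-m}\big).
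\end{equation}
To check it, put $g=n+2-k$. By \eqref{eq:h}, $b_k$ occurs in $h_m$ exactly for $m=g,g+2,\dots$. Let $N'$ be the largest integer at most $N$ with the parity of $g$. The coefficient of $b_k$ in the corresponding sum is $(N'+1)-2\big((N'-g)/2+1\big)=n+1-k$, as required.

\begin{lemma}\label{lemma:q=0}
If $q=0$, then $c_j=h_j$ for all $j$, and $r_++r_-=r_W$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:structure}(c), $D(p)=\sum_kb_k$ for all large primes $p$. Let $t\notin\cS$ and choose $l\geq1$ with $t/p^l<T_{\min}$. By (V1) and Proposition \ref{prop:smith},
\[
\sum_kb_k\leq\dim H^*(W;\F_p)=\dim V^{t/p^l}\leq\dim V^t-2\rk B\leq\sum_kb_k-2\rk B .
\]
Hence $B=0$ on every $V^t$, and $\dim H^k(W;\F_p)=b_k$ for all $k$.

Fix $j$. Choose $b>C+1$ outside $\cS$ with $\rho b-E>j$ for all $\rho\in\mathcal R$. Then choose a large prime $p>b/T_{\min}$, and let $a<T_{\min}$. Every orbit with period less than $b$ has multiplicity less than $p$, so Lemma \ref{lemma:telescope} applies to $[a,b]$. By \eqref{eq:ratio}, all orbits of index $j$ have period less than $b$. By Lemma \ref{lemma:bounded}, $P_b$ has no term of degree at most $j$. Summing coefficients as in \eqref{eq:coefficients}, we obtain
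\[
c_j=\sum_{l\geq0}P_a[j-1-2l]=\sum_{l\geq0}b_{n+2-j+2l}=h_j .
\]
Now \eqref{eq:r} and \eqref{eq:R} give $r_\pm=R_\pm$.
\end{proof}

The next estimate is close to \cite[Lemma 4.1]{FZ}.

\begin{lemma}\label{lemma:difference}
We have $r_+-r_-\geq R_+-R_--q$.
\end{lemma}

\begin{proof}
Subtract \eqref{eq:R} from \eqref{eq:r}, and use \eqref{eq:morse}, \eqref{eq:q} and $\ep(-m)=\ep(m)$. This gives
\[
(r_+-r_-)-(R_+-R_-)=\sum_{|m|\leq N}\ep(m)\big(q-2U_m-2U_{m-1}\big)=q-2U_N .
\]
In the last step we used that $\ep(\pm N)=1$ and $U_{-N-1}=0$. Since $U_N\leq q$, the lemma follows.
\end{proof}

\begin{lemma}\label{lemma:single}
If there is no simple orbit of type $\pm$, then $D_\pm=0$. If there is exactly one, then $D_\pm\leq1$.
\end{lemma}

\begin{proof}
The good orbits whose index $j$ satisfies $\ep(j)=\pm$ are the good iterates of the simple orbits of type $\pm$. This proves the first statement. Suppose that $\ga$ is the only simple orbit of type $\pm$. For $j\geq n+1$ we then have $c_j(\ga)=D_\pm$ if $\ep(j)=\pm$, and $c_j(\ga)=0$ otherwise. Lemma \ref{lemma:rigid}, with $K=2$, gives $D_\pm\leq1$.
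\end{proof}

We can now finish the proof. Suppose that $r<r_W$. We must show that there are at least two simple orbits of each type.

By Lemma \ref{lemma:q=0}, $q\geq1$. Hence $D_+=b_++q\geq2$ and $D_-=b_-+q\geq1$. By Lemma \ref{lemma:single}, there are at least two simple orbits of type $+$ and at least one of type $-$.

Suppose that there is exactly one of type $-$. Then $D_-=1$ by Lemma \ref{lemma:single}, so $q=1$ and $b_-=0$. Thus $R_-=0$ and $R_+=r_W$. Lemma \ref{lemma:difference} gives $r_+\geq r_W-1$. Adding the orbit of type $-$, we get $r\geq r_W$, a contradiction. So there are at least two simple orbits of each type. \qed

\begin{remark}\label{rmk:limit}
For the ball with $n=4$, the relations \eqref{eq:morse} and items (a) and (b) of Theorem \ref{thm:structure} are compatible with four simple orbits. Take positive irrational numbers with $1/x_1+1/x_2=6$ and $1/y_1+1/y_2=5$, and consider the index sequences
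\[
2\lfloor kx_i+1/2\rfloor\qquad\text{and}\qquad2\lfloor ky_i\rfloor+1,\qquad i=1,2 .
\]
The first is realized by the sum of the rotations by the angles $4\pi x_i$ and $-2\pi x_i$, and the second by the rotation by $2\pi y_i$, in each case after adding hyperbolic blocks of index zero. Then $(c_0,c_1,\dots)=(2,4,6,5,6,5,\dots)$, and \eqref{eq:morse} holds with $(U_0,U_1,\dots)=(2,2,4,1,5,0,5,0,\dots)$. We do not claim that these data come from a Reeb flow.
\end{remark}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

Since $\HC_*(W)\neq0$, there is a closed orbit by (V5). Suppose that $\ga$ is the only simple one. Its good iterates have indices of the same parity, so the differential in (V5) vanishes and $\dim\HC_j(W)=c_j(\ga)$ for all $j$. This number is non-zero for arbitrarily large $j$, so $\Delta=\Delta(\ga)$ is positive by \eqref{eq:iteration}. Lemma \ref{lemma:rigid} now shows that $\Delta=\mu(\ga)$ is an integer and that each good iterate $\ga^k$ has index $k\Delta$. The good iterates are either all the iterates or the odd ones, so we are in the exceptional case. \qed

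\end{document}
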